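\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\rd}{\,\mathrm{d}}
\newcommand{\bb}{\mathfrak{b}}
\newcommand{\lan}{\langle}
\newcommand{\ran}{\rangle}
\newcommand{\Om}{\Omega}

\begin{document}

\title{Optimal Hausdorff Gauges for Measures of $p$-Harmonic Type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the measure $\mu$ associated with a positive weak solution of $\nabla\cdot Df(\nabla u)=0$ that vanishes on the boundary of a domain. Here $f$ is homogeneous of degree $p$ and its gradient is $\delta$-monotone. For a bounded simply connected planar domain and $1<p<2$ we prove that $\mu$ is absolutely continuous with respect to length. In fact $\mu(E)\le C\,H^1_\infty(E)^{2-p}$, and the exponent is sharp. This improves theorems of Akman and of Lewis, and is new for the $p$-Laplacian. For $p=2$ we obtain Makarov's gauge for every $f$.

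We also prove that for $p\ge n$ and an arbitrary open set in $\R^n$, the measure $\mu$ is concentrated on a set of $\sigma$-finite $H^{n-1}$ measure. The case $p=n$ was conjectured by Akman, Lewis, and Vogel.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}

Fix $n\ge2$ and $1<p<\infty$. Let $f:\R^n\to[0,\infty)$ be positively homogeneous of degree $p$. Assume that its gradient $Df$ is locally Lipschitz in $\R^n\setminus\{0\}$, and that for some $\Lambda\ge1$,
\begin{equation}\label{ell}
\Lambda^{-1}|\eta|^{p-2}|\xi|^2\le\lan D^2f(\eta)\xi,\xi\ran\le\Lambda|\eta|^{p-2}|\xi|^2
\quad\text{for a.e. $\eta$ and all $\xi$.}
\end{equation}
In the plane this holds for every positive $p$-homogeneous $f$ with $\delta$-monotone gradient \cite[Section 2.1]{A}. We do not assume that $f$ is even. For $u\in W^{1,p}_{\rm loc}(G)$ and a signed Radon measure $\mu$ on the open set $G$, we write $\Delta_fu=\mu$ if
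\begin{equation}\label{meas}
\int\lan Df(\nabla u),\nabla\phi\ran\rd x=-\int\phi\rd\mu
\quad\text{whenever }\phi\in C_0^\infty(G).
\end{equation}
We call $u$ a solution if $\mu=0$, and a subsolution if $\mu\geq0$.

Let $\Om\subset\R^2$ be a bounded simply connected domain and $N$ an open neighborhood of $\partial\Om$. Let $\hat u>0$ be a solution in $\Om\cap N$ with boundary value $0$ on $\partial\Om$ in the Sobolev sense. Extended by $0$, it is a subsolution in $N$, and $\hat\mu=\Delta_f\hat u$ is a finite measure on $\partial\Om$. For $f(\eta)=|\eta|^p$ this is called a $p$-harmonic measure.

We denote by $H^\lambda$ the Hausdorff measure with gauge $\lambda$, and by $H^s$ the one with gauge $r^s$. The content $H^1_\infty(E)$ is the infimum of $\sum r_i$ over all covers of $E$ by discs $B(x_i,r_i)$. For small $r$ put
\[
\lambda_A(r)=r\exp\Big[A\sqrt{\log\tfrac1r\,\log\log\log\tfrac1r}\Big],\qquad
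\tilde\lambda_A(r)=r\exp\Big[A\sqrt{\log\tfrac1r\,\log\log\tfrac1r}\Big].
\]

Makarov \cite{M} proved that the harmonic measure of $\Om$ is absolutely continuous with respect to $H^{\lambda_A}$ for large $A$, and that this can fail for small $A>0$. Jones and Wolff \cite{JW} showed that harmonic measure has dimension at most $1$ in every planar domain. Wolff \cite{W} then showed that it is concentrated on a set of $\sigma$-finite length.

The study of $p\ne2$ began with Bennewitz and Lewis \cite{BL}, and was extended to all simply connected domains by Lewis, Nystr\"om, and Poggi-Corradini \cite{LNP}. For general $f$, Akman \cite{A} proved the following.

\begin{theorem}[Akman]\label{akman}
If $1<p\le2$, then $\hat\mu\ll H^{\tilde\lambda_A}$ for some $A\ge1$. If $p\ge2$, then $\hat\mu$ is concentrated on a set of $\sigma$-finite $H^{\tilde\lambda_A}$ measure for some $A\le-1$.
\end{theorem}

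For the $p$-Laplacian, the best previous result we know of is in \cite{L}.

\begin{theorem}[Lewis]\label{lewis}
Let $f(\eta)=|\eta|^p$. If $1<p<2$, then $\hat\mu\ll H^{\lambda_A}$ for some $A\ge1$. If $p>2$, then $\hat\mu$ is concentrated on a set of $\sigma$-finite $H^1$ measure.
\end{theorem}

The second assertion was extended to space in \cite{ALV15,ALV17}.

\begin{theorem}[Akman, Lewis, Vogel]\label{alv}
Let $f\in C^2(\R^n\setminus\{0\})$ and let $O\subset\R^n$ be open. Let $u>0$ be a solution in $O\cap B(z,r)$ that vanishes on $\partial O\cap B(z,r)$, extended by $0$. Suppose that $p>n$, or that $p=n$ and $\partial O\cap B(z,r)$ is locally uniformly fat for $n$-capacity. Then $\Delta_fu$ is concentrated on a set of $\sigma$-finite $H^{n-1}$ measure.
\end{theorem}

It is conjectured in \cite[Section 1]{ALV15}, for the $n$-Laplacian, that the fatness assumption can be dropped.

Our first result sharpens Theorem \ref{akman} for every $p$, and Theorem \ref{lewis} for $p<2$.

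\begin{theorem}\label{main}
Let $n=2$ and let $f,\Om,\hat u,\hat\mu$ be as above.
\begin{itemize}
\item[a)] If $1<p<2$, then $\hat\mu\ll H^1$. Moreover, there is $C$ such that
\[
\hat\mu(E)\le C\,H^1_\infty(E)^{2-p}\quad\text{for all Borel sets }E.
\]
For every $f$, this fails with any larger exponent when $\partial\Om$ is the von Koch snowflake.
\item[b)] If $p=2$, then $\hat\mu\ll H^{\lambda_A}$ for some $A=A(\Lambda)$.
\item[c)] If $p\ge2$, then $\hat\mu$ is concentrated on a set of $\sigma$-finite $H^1$ measure.
\end{itemize}
\end{theorem}

For $f$ of class $C^2$, part c) is contained in Theorem \ref{alv}. We obtain it from a result that needs no hypothesis on the domain. Pointwise values of Sobolev functions are understood as limits of averages.

\begin{theorem}\label{space}
Let $p\ge n\ge2$ and let $u\ge0$ be a subsolution in an open set $G\subset\R^n$, with $\mu=\Delta_fu$. Then
\[
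\limsup_{r\to0}\frac{\mu(B(x,r))}{r^{n-1}}>0\quad\text{for $\mu$-a.e. $x$ with $u(x)=0$.}
\]
Hence the restriction of $\mu$ to $\{u=0\}$ is concentrated on a set of $\sigma$-finite $H^{n-1}$ measure.
\end{theorem}

\begin{corollary}\label{conj}
Theorem \ref{alv} holds for all $p\ge n$ and all $f$ as in \eqref{ell}, without uniform fatness, and with zero boundary values taken in the Sobolev sense.
\end{corollary}

\begin{remark}
The example of a disc shows that length cannot be replaced by a gauge with $\lambda(r)/r\to0$ in a), or by one with $\lambda(r)/r\to\infty$ in c). By Makarov's examples, the gauge in b) is optimal up to the value of $A$ for $f(\eta)=|\eta|^2$. We do not prove this for each individual $f$. In the plane, Theorem \ref{space} fails for $p<2$ by the snowflake example of \cite{BL}. We do not decide whether it extends to some $p<n$ when $n\ge3$.
\end{remark}

The works \cite{BL,LNP,ALV12,A,ALV17} rest on the sign of $L\log f(\nabla u)$, where $L$ is the linearized operator. Part a) rests on the observation that in the plane $f(\nabla u)^{(2-p)/p}$ is an exact solution of $L\zeta=0$. For rotation invariant equations, related level curve identities go back to Longinetti \cite{Lo} and Alessandrini \cite{Al}. We combine this observation with the device of adding discs to the boundary, as in \cite{M,JW,W,ALV15}.

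For Theorem \ref{space} we do not modify the domain. We replace $u$ by the solution of an obstacle problem that lies above $u$ and whose gradient vanishes on a given compact set. A linear construction in a similar spirit, a regular majorant that agrees with a potential on a compact set, appears in work of Badger and Jain \cite[Section 2.2]{BJ}.

Section \ref{lemmas} contains the basic estimates and identities. Parts a) and b) of Theorem \ref{main} are proved in Section \ref{planeproof}. Theorem \ref{space}, Corollary \ref{conj}, and part c) are proved in Section \ref{spaceproof}.

\section{Some Lemmas}\label{lemmas}

Constants $c\ge1$ depend only on $n,p,\Lambda$, and $\approx$ means comparability up to such constants. Constants $C$ may depend on other fixed data. Suprema of functions are essential suprema. By \eqref{ell} and Euler's formula,
\[
\lan Df(\eta),\eta\ran=pf(\eta)\approx|\eta|^p,\qquad |Df(\eta)|\approx|\eta|^{p-1},
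\]
and $Df$ is strictly monotone. Averaging $f(P\eta)$ over matrices $P$ near the identity gives approximations $f_\varepsilon$ of $f$ that are smooth off the origin, $p$-homogeneous, and satisfy \eqref{ell} with $2\Lambda$.

\subsection{Basic estimates}
We use the comparison principle and the standard theory of the obstacle problem \cite{HKM,MZ}. The symmetry assumption made in \cite{HKM} plays no role in the facts we use. A measure as in \eqref{meas} does not charge sets of zero $p$-capacity. Therefore \eqref{meas} extends to bounded $\phi\in W^{1,p}(G)$ with compact support.

\begin{lemma}\label{basic}
{\rm(i)} If $u\ge0$ and $\Delta_fu=\mu\ge0$ in $B(x,2r)$, then
\[
\sup_{B(x,r)}u\le \frac{c}{r^{n}}\int_{B(x,2r)}u\rd y,\qquad
\mu(B(x,r))\le c\,r^{n-p}\sup_{B(x,2r)}u^{p-1}.
\]
If $\mu=0$, then $\sup_{B(x,r)}u\le c\inf_{B(x,r)}u$.

{\rm(ii)} If $\Delta_fv=g\in L^\infty$ in $B(x,2r)$, then for some $\alpha=\alpha(n,p,\Lambda)>0$,
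\[
\sup_{B(x,r)}|\nabla v|+r^\alpha[\nabla v]_{C^\alpha(B(x,r))}
\le \frac cr\sup_{B(x,2r)}|v|+c\,(r\|g\|_\infty)^{1/(p-1)}.
\]
Moreover, $v\in W^{2,2}_{\rm loc}(\{\nabla v\ne0\})$.
\end{lemma}

For (i) see \cite{HKM,MZ}. The estimate in (ii) is proved in \cite{D,T} for smooth $f$, with structural constants, and passes to our $f$ by means of $f_\varepsilon$. The last assertion follows by taking difference quotients, since the equation is locally uniformly elliptic where $\nabla v\neq0$.

The next lemma is a nonlinear form of Grishin's lemma; see \cite{Fu,BP} for the Laplacian.

\begin{lemma}\label{grishin}
If $u_1\ge u_2$ and $\Delta_fu_i=\mu_i$ in $G$, then $\mu_1\ge\mu_2$ on $\{u_1=u_2\}$.
\end{lemma}

\begin{proof}
Put $w=u_1-u_2$ and let $0\le\phi\in C_0^\infty(G)$. Test both equations with $\phi(1-w/\varepsilon)^+$ and subtract. By monotonicity of $Df$,
\[
\int\phi\,(1-w/\varepsilon)^+\rd(\mu_1-\mu_2)\ge
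-\int\lan Df(\nabla u_1)-Df(\nabla u_2),\nabla\phi\ran(1-w/\varepsilon)^+\rd x.
\]
As $\varepsilon\to0$ the right side tends to $0$, because $\nabla w=0$ a.e. on $\{w=0\}$. The left side tends to $\int_{\{w=0\}}\phi\rd(\mu_1-\mu_2)$.
\end{proof}

\subsection{An identity for $f(\nabla v)$}
Let $v\in C^1(V)\cap W^{2,2}_{\rm loc}(V)$, with $\nabla v\ne0$ in the open set $V$. Put
\[
F=f(\nabla v),\qquad a=Df(\nabla v),\qquad g=\nabla\cdot a.
\]
Let $\bb$ be a local weak$^*$ limit of $D^2f_\varepsilon(\nabla v)$. This is a symmetric matrix with eigenvalues $\approx|\nabla v|^{p-2}$, and a.e.
\[
Da=\bb\,D^2v,\qquad \bb\nabla v=(p-1)a,\qquad \nabla F=D^2v\,a.
\]
The following computation extends those of \cite{ALV12,A,ALV17} to $g\neq0$.

\begin{lemma}\label{identity}
Let $Y=(\bb\nabla F-ga)/F$. There is $\mathcal R\in L^1_{\rm loc}(V)$ such that
\begin{equation}\label{divY}
\int\lan Y,\nabla\zeta\ran\rd x=-\int\zeta\,\frac{\mathcal R}{F}\rd x
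\end{equation}
for all bounded $\zeta\in W^{1,2}(V)$ with compact support, and the following hold a.e.

{\rm(i)} If $n=2$ and $g=0$, then $\mathcal R=\frac{p-2}{p}\lan\bb\nabla F,\nabla F\ran/F$ and $\lan\bb\nabla F,\nabla F\ran\approx|\nabla v|^{3p-4}|D^2v|^2$.

{\rm(ii)} If $p\ge n$, then $\mathcal R\ge-g^2-4|g|\,|\lan a,\nabla F\ran|/F$.
\end{lemma}

\begin{proof}
Put $p'=p/(p-1)$ and $S=\bb^{1/2}D^2v\,\bb^{1/2}$, and let $e$ be the unit vector in the direction of $\bb^{1/2}\nabla v$. Then $S$ is symmetric, $\operatorname{tr}S=g$, and $\operatorname{tr}((Da)^2)=|S|^2$. Since $|\bb^{1/2}\nabla v|^2=p(p-1)F$, we have
\[
\lan\bb\nabla F,\nabla F\ran=p'F|Se|^2,\qquad \lan a,\nabla F\ran=p'F\lan Se,e\ran.
\]
For every $W^{1,2}$ vector field $a$, smoothing shows that $\nabla\cdot[(Da)a-ga]=\operatorname{tr}((Da)^2)-g^2$ in the sense of distributions. Here $(Da)a=\bb\nabla F$. Testing with $\zeta/F$ gives \eqref{divY} with
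\[
\mathcal R=|S|^2-g^2-p'|Se|^2+p'g\lan Se,e\ran.
\]
A symmetric $2\times2$ matrix with zero trace satisfies $|S|^2=2|Se|^2$, and (i) follows.

For (ii), use an orthonormal basis with first vector $e$. Then
\[
|S|^2\ge S_{11}^2+2\sum_{j>1}S_{1j}^2+\frac{(g-S_{11})^2}{n-1}.
\]
Since $p'-1\le1/(n-1)\le1$, we get
\[
|S|^2-p'|Se|^2\ge\frac{(g-S_{11})^2-S_{11}^2}{n-1}\ge-2|g||S_{11}|.
\]
Thus $\mathcal R\ge-g^2-4|g||S_{11}|$, and $|S_{11}|\le|\lan a,\nabla F\ran|/F$.
\end{proof}

\subsection{The capacitary function}
In this subsection $n=2$. Call a bounded simply connected domain $\Om$ \emph{normalized} if $0\in\Om$ and $2\le d(0,\partial\Om)\le4$. Its \emph{capacitary function} $u$ minimizes $\int f(\nabla u)\rd x$ among functions in $W^{1,p}_0(\Om)$ that equal $1$ on $B(0,1)$. We extend $u$ by $0$. It is a solution in $D=\Om\setminus\overline{B(0,1)}$. Let $\mu=\Delta_fu$ in $\R^2\setminus\overline{B(0,1)}$, and let $F,a,\bb$ be as above with $v=u$.

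Put $\beta=\Lambda^2$. The Hessian of $|z|^{-\beta}$ has eigenvalues $\beta(\beta+1)|z|^{-\beta-2}$ and $-\beta|z|^{-\beta-2}$. Hence \eqref{ell} gives
\begin{equation}\label{barrier}
\Delta_f(|z|^{-\beta})\ge0,\qquad \Delta_f(-|z|^{-\beta})\le0\qquad\text{in }\R^2\setminus\{0\}.
\end{equation}

\begin{lemma}\label{cap}
Let $\Om$ be normalized.

{\rm(i)} The function $u$ is continuous in $\R^2$. For $z\in D$ we have $u(z)\le c\,d(z,\partial\Om)^{1/c}$ and $1-u(z)\le c(|z|-1)$.

{\rm(ii)} We have $\nabla u\ne0$ in $D$, and $\{u=t\}$ is a $C^1$ Jordan curve for $0<t<1$.

{\rm(iii)} $\mu(\partial\Om)=p\int F\rd x\le c$.

{\rm(iv)} If $\hat\mu$ is as in Theorem \ref{main}, then $\hat\mu\le C\mu$.
\end{lemma}

\begin{proof}
H\"older continuity at $\partial\Om$, for both $u$ and $\hat u$, is \cite[Lemma 2.5]{A}. The bound for $1-u$ follows from \eqref{barrier} by comparison in $1<|z|<2$. Part (ii) is \cite[Lemma 2.10]{A}, whose proof by the argument principle does not use the radius of the inner disc. For (iii), test the equation with $1-u$, and compare the energy of $u$ with that of a cutoff function supported in $B(0,2)$. Finally, the comparison principle gives $\hat u\le Cu$ near $\partial\Om$. So (iv) follows from Lemma \ref{grishin}.
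\end{proof}

For $0\le\gamma\le1$ and $0<t<1$ define the continuous function
\[
\Phi_\gamma(t)=p\int_{\{u=t\}}\frac{F^{1+\gamma}}{|\nabla u|}\rd H^1,
\qquad\text{and put}\qquad\gamma_0=\frac{2-p}{p}.
\]
By Lemmas \ref{cap}(i) and \ref{basic}(ii), $|\nabla u|\le c$ on $\{1/4\le u\le3/4\}$. The coarea formula and Lemma \ref{cap}(iii) then give
\begin{equation}\label{middle}
\int_{1/4}^{3/4}\Phi_\gamma\rd t\le c.
\end{equation}

\begin{lemma}\label{level}
For $\Theta\in C_0^\infty(0,1)$,
\begin{equation}\label{second}
(p-1)\int_0^1\Theta''\Phi_\gamma\rd t=\gamma(\gamma-\gamma_0)\int_D\Theta(u)F^{\gamma-2}\lan\bb\nabla F,\nabla F\ran\rd x.
\end{equation}
In particular, if $1<p<2$, then $\Phi_{\gamma_0}$ is affine and
\begin{equation}\label{L2}
\frac1t\int_{\{t/2<u<t\}}|\nabla u|^2\rd x\le c\qquad\text{for }0<t<1.
\end{equation}
\end{lemma}

\begin{proof}
Take $\zeta=\gamma\Theta(u)F^\gamma$ in \eqref{divY}. By Lemma \ref{identity}(i) and $\bb\nabla u=(p-1)a$,
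\[
(p-1)\int\Theta'(u)\lan a,\nabla F^\gamma\ran\rd x
=\gamma(\gamma_0-\gamma)\int\Theta(u)F^{\gamma-2}\lan\bb\nabla F,\nabla F\ran\rd x.
\]
Since $\nabla\cdot a=0$ and $\lan a,\nabla u\ran=pF$, the integral on the left equals $-p\int\Theta''(u)F^{1+\gamma}\rd x$. The coarea formula gives \eqref{second}.

If $p<2$, then $\Phi_{\gamma_0}$ is affine and nonnegative, so $\Phi_{\gamma_0}\le c$ by \eqref{middle}. As $F^{1+\gamma_0}=F^{2/p}\approx|\nabla u|^2$, we get \eqref{L2}.
\end{proof}

\begin{lemma}\label{gauss}
If $p=2$, then $\Phi_\gamma(t)\le c\,t^{-c\gamma^2}$ for $0<t\le1/2$ and $0<\gamma\le1$.
\end{lemma}

\begin{proof}
Let $z\in D$ with $u(z)\le1/2$, and put $d=d(z,\partial D)$. By Lemma \ref{cap}(i), $d(z,\partial\Om)\le cd$. We first show that
\begin{equation}\label{bloch}
|\nabla u|\approx\frac{u(z)}{d}\ \text{ in }B(z,d/2),\qquad \int_{B(z,d/2)}|\nabla\log F|^2\rd x\le c.
\end{equation}
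The first assertion is the fundamental inequality of \cite{LNP,A}. For $p=2$ it has the following short proof.

Lemma \ref{basic} gives $|\nabla u|\le cu(z)/d$ in $B(z,3d/4)$. Let $\tilde u$ be the stream function, whose gradient is $a$ rotated by a right angle. It is defined modulo its period $m$. By Lemma \ref{cap}(ii), $\Xi=(u,\tilde u)$ is a $C^1$ diffeomorphism of $D$ onto $(0,1)\times(\R/m\mathbb Z)$. Also $|D\Xi|^2\le cF\le c|\det D\Xi|$.

Suppose that $|\nabla u|\le\varepsilon u(z)/d$ in $B(z,d/2)$, with $\varepsilon$ small. Then $\Xi(B(z,d/2))$ lies within distance $c\varepsilon u(z)$ of $\Xi(z)$. Take a logarithmic cutoff that equals $1$ on this set and vanishes at distance at least $u(z)/2$ from $\Xi(z)$. Its pullback by $\Xi$ equals $1$ on $B(z,d/2)$, vanishes off $\Om$, and has Dirichlet integral at most $c/\log(1/\varepsilon)$. But $\R^2\setminus\Om$ is connected, unbounded, and meets $B(z,cd)$. So this Dirichlet integral is at least $1/c$, and $\varepsilon\ge1/c$.

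By Lemma \ref{identity}(i), $\log F$ solves the uniformly elliptic equation $\nabla\cdot(\bb\nabla\log F)=0$. Thus $c+2\log(u(z)/d)-\log F$ is a positive solution in $B(z,3d/4)$ that is bounded by a constant at some point of $B(z,d/2)$. The inequalities of Harnack and Caccioppoli now give \eqref{bloch}.

By \eqref{bloch} and Lemma \ref{basic}(ii), there is $\kappa=\kappa(\Lambda)\in(0,1/2)$ with two properties: $u<3/4$ in $B(z,\kappa d)$, and $\{u\ge u(z)\}\cap B(z,\kappa d)$ has area at least $d^2/c$. Cover $\{t<u\le1/2\}$ by such discs, with bounded overlap and with centers $z_j$ in this set. By \eqref{bloch} and \eqref{middle},
\begin{align*}
\int_{\{t<u\le1/2\}}uF^\gamma|\nabla\log F|^2\rd x
&\le c\sum_ju(z_j)F(z_j)^\gamma\\
&\le c\int_{\{t<u<3/4\}}\frac{F^{1+\gamma}}u\rd x
\le c+c\int_t^{1/2}\Phi_\gamma(s)\frac{\rd s}{s}.
\end{align*}
By \eqref{second}, $\Phi_\gamma$ is convex. So \eqref{middle} bounds $\Phi_\gamma$ and its one-sided derivatives at $1/2$. Taylor's formula, \eqref{second}, and the last display give
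\[
\Phi_\gamma(t)\le c+c\gamma^2\int_t^{1/2}\Phi_\gamma(s)\frac{\rd s}s.
\]
Gronwall's inequality finishes the proof.
\end{proof}

\section{Proof of Theorem \ref{main}, parts a) and b)}\label{planeproof}

After a translation and a dilation we may assume that $0\in\Om$ and $d(0,\partial\Om)=4$. By Lemma \ref{cap}(iv), it suffices to prove the upper bounds for the capacitary measure $\mu$.

Let $U$ be a finite union of closed discs $\overline{B(x_i,r_i)}$ with $x_i\in\partial\Om$ and $r_i\le1$. Let $\Om'$ be the component of $\Om\setminus U$ containing $0$. Since $(\R^2\setminus\Om)\cup U$ is connected, $\Om'$ is simply connected, and it is normalized. Let $u'$ and $\mu'$ be its capacitary function and measure.

\begin{lemma}\label{key}
Let $1<p\le2$, $T>0$, $0<t\le1/2$, and $t/T\le\frac12\min r_i$. Then
\[
\mu(U)\le c\,T^{p-1}\sum_ir_i+\frac{c\,T^{p-2}}{t}\int_{\{t/2<u'<t,\ |\nabla u'|\ge T/c\}}|\nabla u'|^2\rd x.
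\]
\end{lemma}

\begin{proof}
We have $u'\le u$, so $\mu'\le\mu$ on $\partial\Om$ by Lemma \ref{grishin}. Since $u'$ is admissible in the minimum problem for $u$, Lemma \ref{cap}(iii) gives $\mu'(\partial\Om')\ge\mu(\partial\Om)$. As $\partial\Om'\setminus U\subset\partial\Om$, subtraction yields
\[
\mu(U)\le\mu'(\Gamma),\qquad\text{where }\Gamma=\partial\Om'\cap U\subset\bigcup_i\partial B(x_i,r_i).
\]
For $x\in\Gamma$ put $s(x)=d(x,\{u'>t\})>0$. Let $\Gamma_1=\{x\in\Gamma:s(x)>t/T\}$ and $\Gamma_2=\Gamma\setminus\Gamma_1$.

Let $x\in\Gamma_1$ and $\sigma=t/(3T)$. There is a disc $\overline{B(y,\sigma)}\subset U$ with $x$ on its boundary. The function $u'$ vanishes on this disc, and $u'\le t$ on $\overline{B(y,2\sigma)}$. By \eqref{barrier} and comparison,
\[
u'(z)\le ct\big(1-\sigma^\beta|z-y|^{-\beta}\big)\le cT|z-x|\qquad\text{for }\sigma<|z-y|<2\sigma.
\]
Lemma \ref{basic}(i) gives $\mu'(B(x,r))\le cT^{p-1}r$ for $r<\sigma/2$. Hence
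\[
\mu'(\Gamma_1)\le cT^{p-1}\sum_i r_i.
\]

Next choose points $y_j\in\Gamma_2$, with $s_j=s(y_j)$, such that the discs $B(y_j,s_j/10)$ are disjoint and the discs $B(y_j,s_j/2)$ cover $\Gamma_2$. Since $u'\le t$ in $B(y_j,s_j)$, $s_j\le t/T$, and $p\le2$, Lemma \ref{basic}(i) gives
\begin{equation}\label{gamma2}
\mu'(\Gamma_2)\le c\sum_js_j^{2-p}t^{p-1}\le c\,T^{p-2}\sum_jt.
\end{equation}

The sets $\{u'>t\}$ and $\R^2\setminus\Om'$ are connected, and neither is contained in $B(y_j,2s_j)$. So both meet every circle $\partial B(y_j,r)$ with $s_j<r<2s_j$. The integral of $|\nabla u'|$ over the part of such a circle in $\{t/2<u'<t\}$ is therefore at least $t/2$. The points where $|\nabla u'|<t/(16\pi s_j)$ contribute at most $t/4$. Integrating in $r$, we get
\[
t\le\frac4{s_j}\int_{P_j}|\nabla u'|\rd x,\qquad
P_j=B(y_j,2s_j)\cap\Big\{\frac t2<u'<t,\ |\nabla u'|\ge\frac t{16\pi s_j}\Big\}.
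\]
By disjointness, a given point lies in at most $c$ of the discs $B(y_j,2s_j)$ with $s_j$ in a given dyadic interval. Summing a geometric series gives
\[
\sum_js_j^{-1}\mathbf 1_{P_j}\le c|\nabla u'|/t.
\]
Also $|\nabla u'|\ge T/(16\pi)$ on each $P_j$. These estimates and \eqref{gamma2} prove the lemma.
\end{proof}

\begin{proof}[Proof of the inequality in a)]
Apply Lemma \ref{key} with $T=(\sum r_i)^{-1}$ and $t$ small, and use \eqref{L2} for $u'$. This gives
\[
\mu(U)\le c\Big(\sum r_i\Big)^{2-p}.
\]
If some $r_i>1$, the same bound follows from Lemma \ref{cap}(iii). Any cover of a compact set $E\subset\partial\Om$ by discs can be replaced by a finite cover centered on $\partial\Om$, at the cost of doubling the radii. Thus $\mu(E)\le cH^1_\infty(E)^{2-p}$. Inner regularity extends this to Borel sets.
\end{proof}

\begin{proof}[Proof of b)]
Let $k$ be a large integer and $L=2^{k+1}$. Suppose that all radii in $U$ lie in $[e^{-L},e^{-L/2})$. Put
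\[
t=e^{-L},\qquad \gamma=\sqrt{\frac{\log k}{L}},\qquad T=\exp\Big[\frac A2\sqrt{L\log k}\Big].
\]
Since $L\log k\le4\log\frac1{r_i}\log\log\log\frac1{r_i}$, we have $Tr_i\le\lambda_A(r_i)$. By Lemma \ref{gauss} for $u'$, the last term in Lemma \ref{key} is at most
\[
c\,T^{-2\gamma}t^{-c\gamma^2}=c\,k^{c-A}.
\]
Fix $A=A(\Lambda)$ so large that this is at most $ck^{-2}$. Then $\mu(U)\le c\sum\lambda_A(r_i)+ck^{-2}$.

Now let $E\subset\partial\Om$ be compact with $H^{\lambda_A}(E)=0$, and let $k_0$ be large. Cover $E$ by finitely many discs centered on $\partial\Om$, with $r_i<\exp(-2^{k_0})$ and $\sum\lambda_A(r_i)<1/k_0$. Group the discs according to $k\ge k_0$ and sum. This gives $\mu(E)\le c/k_0$, so $\mu(E)=0$. Part b) follows by inner regularity.
\end{proof}

\begin{proof}[Proof of the sharpness in a)]
Let $\partial\Om$ be the von Koch snowflake, let $1<p<2$, and take $\hat u=u$. For $z\in\Om$ near $\partial\Om$ and $d=d(z,\partial\Om)$ we use the known estimates
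\begin{equation}\label{fund}
|\nabla u(z)|\approx\frac{u(z)}d,\qquad u(z)^{p-1}\le c\,d^{p-2}\mu(B(z,5d));
\end{equation}
see \cite[Lemmas 2.6 and 2.11]{A} and \cite[Theorem 1.5]{LNP}. Suppose that $\mu(E)\le CH^1_\infty(E)^\theta$ for all $E$, with $\theta>2-p$. We may assume that $\theta<1$. Put $\gamma=\gamma_0/2$ and
\[
I=\int_{\{0<u<1/2\}}\frac{F^{1+\gamma}}u\rd x.
\]
We show that $I$ is both infinite and finite.

Let $t$ be small and $\Sigma_t=\{t/2<u<t\}$. Suppose that $M$ Whitney squares of $\Om$ with side $r$ meet $\Sigma_t$. On them $|\nabla u|\approx q:=t/r$. Suitable fixed dilates of these squares have bounded overlap, and by \eqref{fund} each has $\mu$ measure at least $tq^{p-2}/c$. Hence $Mtq^{p-2}\le C(Mt/q)^\theta$, that is,
\[
Mt\le Cq^{-\tau},\qquad \tau=\frac{\theta+p-2}{1-\theta}>0.
\]
These squares contribute at most $cMt$ to $t^{-1}\int_{\Sigma_t}|\nabla u|^2$. Summing over dyadic $r$ gives
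\begin{equation}\label{ui}
\frac1t\int_{\Sigma_t\cap\{|\nabla u|>T\}}|\nabla u|^2\rd x\le CT^{-\tau}.
\end{equation}

The affine function $\Phi_{\gamma_0}$ has a positive limit at $0$. Otherwise $\int_{\{u<t\}}|\nabla u|^2\le Ct^2$, so the functions $\min(u/t,1)$ would be bounded in $W^{1,2}(\R^2)$. Their limit $\mathbf 1_\Om$ would then belong to this space, which is false. Thus $t^{-1}\int_{\Sigma_t}|\nabla u|^2\ge1/C$. Taking $T$ large in \eqref{ui}, we get $t^{-1}\int_{\Sigma_t}F^{1+\gamma}\ge1/C$ for all small $t$. Hence $I=\infty$.

On the other hand, $\Phi_\gamma$ is nonnegative and concave by \eqref{second}. So $t$ is integrable on $(0,1/2)$ against the measure $-\Phi_\gamma''$. By \eqref{second} and Lemma \ref{identity}(i),
\begin{equation}\label{square}
\int_{\{0<u<1/2\}}uF^\gamma|\nabla u|^{p-4}|D^2u|^2\rd x<\infty.
\end{equation}

Let $Q$ be a small Whitney square with center $z$, and let $d=d(z,\partial\Om)$. By self-similarity, $\partial\Om\cap B(z,2d)$ contains the vertices $w_1,w_2,w_3$ of a triangle whose altitudes are at least $d/c$. Fix a small $\varepsilon>0$. Since $\Om$ is a uniform domain, there is a union $Q^*\supset Q$ of at most $C(\varepsilon)$ Whitney squares that has connected interior and contains points $z_i$ with $|z_i-w_i|\le\varepsilon d$. We claim that for some $\delta=\delta(\varepsilon)>0$,
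\begin{equation}\label{nonflat}
\int_{Q^*}|D^2u|^2\rd x\ge\delta|\nabla u(z)|^2.
\end{equation}

Suppose that this fails with $\delta$ small, and let $\ell$ be the first order Taylor polynomial of $u$ at $z$. Poincar\'e's inequality and the H\"older estimate for $\nabla u$ give
\[
|\nabla u-\nabla\ell|\le\varepsilon|\nabla\ell|,\qquad |u-\ell|\le\varepsilon d|\nabla\ell|\qquad\text{on }Q^*.
\]
By \eqref{fund}, $u(z_i)\le c\varepsilon d|\nabla\ell|$. So $|\ell(w_i)|\le c\varepsilon d|\nabla\ell|$ for $i=1,2,3$. For small $\varepsilon$ this contradicts the bound on the altitudes, and \eqref{nonflat} follows.

By \eqref{fund} and \eqref{nonflat}, $\int_QF^{1+\gamma}/u$ is at most $C$ times the integral over $Q^*$ of the integrand in \eqref{square}. The sets $Q^*$ have bounded overlap, so $I<\infty$. This is the desired contradiction.
\end{proof}

\section{Proof of Theorem \ref{space}}\label{spaceproof}

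In this section $p\ge n$, and $u,\mu,G$ are as in Theorem \ref{space}. We first show that $u$ vanishes faster than linearly at its zeros where $\mu$ has zero density.

\begin{lemma}\label{flat}
If $u(x)=0$ and $\mu(B(x,r))=o(r^{n-1})$ as $r\to0$, then $m(r):=\sup_{B(x,r)}u=o(r)$.
\end{lemma}

\begin{proof}
Suppose that $m(s)\ge\kappa s$ for some $\kappa>0$ and arbitrarily small $s$. Given such an $s$, let $r=2^js$, where $j\ge0$ is the first index for which $m(2r)\le4m(r)$. Up to this index we have $m(2^is)\ge4^i\kappa s$. Since $u$ is locally bounded, $j$ exists and $r\le C\sqrt s$. We obtain radii $r_k\to0$ with $m(r_k)\ge\kappa r_k$ and $m(2r_k)\le4m(r_k)$.

Put $u_k(y)=u(x+r_ky)/m(r_k)$ and $\mu_k=\Delta_fu_k$, and write $B_s=B(0,s)$. Then $u_k(0)=0$, $\sup_{B_1}u_k=1$, and $u_k\le4$ in $B_2$. Moreover,
\[
\mu_k(B_s)\le\kappa^{1-p}r_k^{1-n}\mu(B(x,sr_k)).
\]
So $\mu_k\to0$ on bounded sets, and $\varepsilon_k:=\sup_{s\le2}s^{1-n}\mu_k(B_s)\to0$.

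Let $0\le\zeta\in C_0^\infty(\R^n)$ equal $1$ on $B_2$. Testing with $\zeta^p(1+u_k)^{1-p}$ gives
\[
\int\zeta^p|\nabla\log(1+u_k)|^p\rd y\le c\int|\nabla\zeta|^p\rd y+c\int\zeta^p\rd\mu_k.
\]
Since $p\ge n$, we can make $\int|\nabla\zeta|^p$ arbitrarily small. With $J_k(s)=\int_{B_s}|\nabla u_k|^p$, it follows that $J_k(2)\to0$. If $p>n$, Morrey's inequality gives a contradiction.

Let $p=n$ and $s\le1$. Test with $\zeta^n(u_k-b)$, where now $\zeta$ is a cutoff between $B_s$ and $B_{2s}$, and $b$ is the mean of $u_k$ over $B_{2s}\setminus B_s$. Poincar\'e's inequality gives
\[
J_k(s)\le c\,[J_k(2s)-J_k(s)]+c\,\varepsilon_ks^{n-1}.
\]
Adding $cJ_k(s)$ to both sides and iterating, we get $J_k(s)\le cs^{1/c}(J_k(2)+\varepsilon_k)$. The means of $u_k$ over $B_s$ and $B_{2s}$ differ by at most $cJ_k(2s)^{1/n}$, and they tend to $0$ as $s\to0$. So the mean over $B_2$ is at most $c(J_k(2)+\varepsilon_k)^{1/n}$, which tends to $0$. By Lemma \ref{basic}(i), this contradicts $\sup_{B_1}u_k=1$.
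\end{proof}

\begin{lemma}\label{null}
Let $E\subset G$ be compact, and suppose that $\sup_{B(x,r)}u=o(r)$ as $r\to0$, uniformly for $x\in E$. Then $\mu(E)=0$.
\end{lemma}

\begin{proof}
Splitting $E$, we may assume that $\emptyset\ne E\subset B(x_0,R/2)$, where $B=B(x_0,R)\Subset G$. Put $M=1+\sup_Bu$.

\smallskip
\emph{Step 1: the obstacle.} Let $h(y)=\max\{\lan y,\eta\ran:f(\eta)\le1\}$. Since $\{f\le1\}$ is strictly convex, $h$ is $C^1$ off the origin, and $\nabla h(y)$ is the maximizing $\eta$. Therefore
\[
f(\nabla h)=1,\qquad Df(\nabla h(y))=p\,y/h(y).
\]
Put $\rho(y)=\min_{x\in E}h(y-x)\approx d(y,E)$. By hypothesis $u\le\rho\,\epsilon(\rho)$ a.e. in $B$, for some bounded positive function $\epsilon$ with $\epsilon(0+)=0$.

The function $\omega(s)=\sup_{\sigma>0}\epsilon(\sigma)\min\{1,(s/\sigma)^{1/p}\}$ is nondecreasing, majorizes $\epsilon$, and tends to $0$ at $0$. Also $s^{-1/p}\omega(s)$ is nonincreasing. Mollify $\omega$ in the variable $\log s$, integrate, and multiply by a large constant. This gives $\varphi\in C^1[0,\infty)\cap C^2(0,\infty)$ with
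\begin{equation}\label{phi}
\varphi(0)=\varphi'(0)=0,\qquad \varphi'(s)>0,\qquad 0\le s\varphi''(s)\le\varphi'(s)/p\quad(s>0),
\end{equation}
such that $\psi=\varphi(\rho)$ satisfies $\psi\ge u$ in $B$ and $\psi>M$ outside $B(x_0,3R/4)$.

For $x\in E$ let $\psi_x(y)=\varphi(h(y-x))$. By \eqref{phi}, $\varphi'(s)^{p-1}/s$ is nonincreasing. So for $y\notin E$ and $s=h(y-x)\geq\rho(y)$,
\[
\Delta_f\psi_x=p(p-1)\varphi'(s)^{p-2}\varphi''(s)+p(n-1)\frac{\varphi'(s)^{p-1}}s
\le pn\frac{\varphi'(\rho)^{p-1}}{\rho}=:g_0.
\]
The minimum of finitely many supersolutions of $\Delta_fw=g_0$ is again a supersolution. Take minima over the first $j$ points of a dense sequence in $E$. These converge to $\psi$, and their gradients converge a.e. and locally boundedly. Hence $\Delta_f\psi\le g_0$ in $\R^n\setminus E$. In particular, $\Delta_f\psi$ is a signed Radon measure there.

\smallskip
\emph{Step 2: the majorant.} Let $v$ minimize $\int_Bf(\nabla v)\rd x$ subject to $v-M\in W^{1,p}_0(B)$ and $v\le\psi$. Then $0\le v\le M$, $v$ is continuous in $\overline B$, and $v=M$ on $\partial B$. Also $\nu=\Delta_fv$ is a positive measure supported in the compact set $\{v=\psi\}\subset B$, so it is finite.

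Since $\max(u,v)$ is admissible and $u$ is a subsolution,
\[
\int_B\lan Df(\nabla u)-Df(\nabla v),\nabla(u-v)^+\ran\rd x\le0.
\]
Thus $u\le v$. Both functions vanish on $E$, so $\mu(E)\le\nu(E)$ by Lemma \ref{grishin}. It remains to prove that $\nu(E)=0$.

Let $K=\{v=\psi\}\setminus E$. Lemma \ref{grishin}, applied to $\psi\ge v$, shows that in $B\setminus E$ the measure $\nu$ has a density $g$ with $0\le g\le g_0\mathbf 1_K$. So $v\in C^1(B\setminus E)$, and Lemma \ref{identity} applies in $V=\{y\in B\setminus E:\nabla v(y)\ne0\}$. From now on $F=f(\nabla v)$ and $a=Df(\nabla v)$. Lemma \ref{basic}(ii) in $B(y,d(y,E)/2)$, together with \eqref{phi}, gives $|\nabla v(y)|\le c\varphi'(\rho(y))$ near $E$. Hence
\begin{equation}\label{small}
F(y)\to0\quad\text{as }d(y,E)\to0,
\end{equation}
where we put $F=0$ on $E$, since $\nabla v=0$ a.e. there. In particular, $F$ is bounded by some constant $F_*>1$ on the compact set $\{v\le M/2\}$.

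At a point of $K$, one of the functions $\psi_x$ touches $v$ from above. So $F=\varphi'(\rho)^p>0$ on $K$. Sobolev functions that agree on a set have equal gradients a.e. on it, so $|\nabla F|\le cF/\rho$ a.e. on $K$ by \eqref{phi}. On $K$ we also have $v\le\rho\varphi'(\rho)$. Therefore
\[
vg\le cF,\qquad v|\lan a,\nabla F\ran|\le cF^2\qquad\text{a.e. on }K.
\]
Since $g=0$ off $K$, Lemma \ref{identity}(ii) gives
\begin{equation}\label{error}
\mathcal R/F\ge-c\,g/v\qquad\text{a.e. in }V\cap\{v>0\}.
\end{equation}

\smallskip
\emph{Step 3: a logarithmic estimate.} We claim that
\begin{equation}\label{entropy}
\frac1t\int_{\{t<v<2t\}}F\log\frac{F_*}F\rd x\le C\qquad\text{for }0<t<M/8,
\end{equation}
with $C$ independent of $t$.

Let $\vartheta$ vanish on $[0,t]$ and satisfy $\vartheta''=t^{-1}\mathbf 1_{(t,2t)}$. Let $\Theta$ be the product of $\vartheta$ and a fixed smooth cutoff that equals $1$ on $[0,M/4]$ and $0$ on $[M/2,\infty)$. Then $0\le\Theta(s)\le s$ and $|\Theta'|\le C$. Also $|\Theta''|\le C$ on $[M/4,M/2]$.

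Put $\chi(s)=\min\{1,(ks-1)^+\}$, where $k$ is so large that $F>2/k$ on the compact set $K\cap\{t\le v\le M/2\}$. On $\{v\le M/2\}$ define
\[
w=\int_F^{F_*}\chi(s)\frac{\rd s}s.
\]
Then $0\le w\le\log(F_*/F)$ and $\nabla w=-\chi(F)\nabla F/F$.

The function $\zeta=\Theta(v)\chi(F)$ has compact support in $V$, so we may use it in \eqref{divY}. Where $\Theta(v)\chi'(F)\ne0$ we have $g=0$, and hence $\lan Y,\nabla F\ran\ge0$. By \eqref{error},
\[
\int\Theta'(v)\chi(F)\lan Y,\nabla v\ran\rd x\le c\int\frac{\Theta(v)}v\,g\rd x\le c\,\nu(B).
\]
Now $\lan Y,\nabla v\ran=(p-1)\lan a,\nabla F\ran/F-pg$. Since $|\Theta'|\le C$ and $\int g\le\nu(B)$, we obtain
\[
-\int\Theta'(v)\lan a,\nabla w\ran\rd x\le C.
\]
Testing $\nabla\cdot a=g$ with $\Theta'(v)w$ turns this into
\[
\int w\,\big[p\,\Theta''(v)F+\Theta'(v)g\big]\rd x\le C.
\]

On $\{M/4\le v\le M/2\}$ we have $wF\le F_*$. There also $wg\le Cg$, because $F$ has a positive lower bound on $K\cap\{v\geq M/4\}$. So the integral over this set is bounded in absolute value, independently of $t$ and $k$. On $\{v<M/4\}$ we have $\Theta'(v)wg\ge0$ and $\Theta''=t^{-1}\mathbf 1_{(t,2t)}$. Thus $t^{-1}\int_{\{t<v<2t\}}wF\le C$. Letting $k\to\infty$ gives \eqref{entropy}.

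\smallskip
\emph{Step 4: conclusion.} Let $0<\delta<1$. By \eqref{small} there is $\phi\in C_0^\infty(B)$ with $0\le\phi\le1$, $\phi=1$ on $E$, and $F\le\delta$ on the support of $\phi$. Test $\Delta_fv=\nu$ with $\phi\,(1-\vartheta'(v))$ to get
\[
\nu(E)\le-\int\lan a,\nabla\phi\ran(1-\vartheta'(v))\rd x+\frac pt\int_{\{t<v<2t\}}\phi F\rd x.
\]
The first term tends to $0$ as $t\to0$, since $a=0$ a.e. on $\{v=0\}$. By \eqref{entropy}, the second is at most $C/\log(F_*/\delta)$. Letting $t\to0$ and then $\delta\to0$ gives $\nu(E)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{space}]
Let $Z$ be the Borel set of points where $u(x)=0$ and $\mu(B(x,r))=o(r^{n-1})$. By Lemma \ref{flat}, the lower semicontinuous functions $x\mapsto2^j\sup_{B(x,2^{-j})}u$ tend to $0$ on $Z$. Suppose that $\mu(Z)>0$. By Egorov's theorem and inner regularity, the convergence is uniform on a compact set $E\subset Z$ with $\mu(E)>0$. This contradicts Lemma \ref{null}, so $\mu(Z)=0$.

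By Vitali's covering lemma, for each $j$ the set where $\limsup_{r\to0}r^{1-n}\mu(B(x,r))>1/j$ has locally finite $H^{n-1}$ measure in $G$. The union of these sets carries the restriction of $\mu$ to $\{u=0\}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{conj} and of Theorem \ref{main} c)]
The solution, extended by $0$, is a nonnegative subsolution. It vanishes off the open set, except on a set of zero $p$-capacity. Its measure is supported off the open set and does not charge sets of zero capacity. So this measure is concentrated on the zero set, and Theorem \ref{space} applies.
\end{proof}

\end{document}
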